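\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{definition}{Definition}
\newtheorem{cond}{Condition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}^2}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}

\title{Eshelby's conjecture for three-dimensional inclusions:\\ the anisotropic case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

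\begin{abstract}
In this paper we study Eshelby's conjecture that the ellipsoid is the only elastic inclusion in which every uniform eigenstress produces a uniform strain. We prove it for convex inclusions in every three-dimensional anisotropic medium. For inclusions of arbitrary shape, we prove it under an algebraic condition on the elasticity tensor. This condition holds for all cubic and all transversely isotropic media, and outside a proper algebraic subset of each lower symmetry class, including the triclinic one. The proofs reduce the elastic system to a scalar potential with a definite energy and then vary the size of the inclusion.
\end{abstract}

\noindent{\footnotesize Mathematics Subject Classification (MSC2020): 74B05, 74E10, 35N25, 31B20.}

\section{Introduction}

This paper is concerned with the shape of elastic inclusions that respond uniformly to uniform loads. Eshelby \cite{E57} discovered that a uniform eigenstress in an ellipsoidal region of an infinite solid creates a uniform strain in that region. The same is true in every anisotropic solid \cite{KM71,AB}. This fact underlies the usual models of precipitates in crystals and most effective medium approximations. Eshelby conjectured in 1961 that no other shape has this property \cite{E61}. When uniformity is required for all uniform eigenstresses, the statement is called the weak Eshelby conjecture. This is the form studied here.

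For isotropic media, the planar case is treated in \cite{Sen,RS}, and the three-dimensional case was settled by Kang and Milton \cite{KM} and by Liu \cite{Liu}. The strong form, in which one eigenstress is given, is studied in \cite{ACK}. For anisotropic media, Yuan, Huang and Wang \cite{YHW} proved the weak conjecture for certain tensors of cubic, transversely isotropic, orthotropic and monoclinic symmetry. To our knowledge, all earlier proofs in three dimensions reduce the problem to the Newtonian potential and apply the theorem of Dive \cite{Dive} and Nikliborc \cite{Nik} or an equivalent obstacle problem. They therefore concern media for which the determinant of the acoustic tensor has a quadratic factor. In general there is no such factor, even for cubic crystals \cite{Head}, and the elastic system has no maximum principle to take its place.

We have two main results.
\begin{itemize}
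\item[(i)] The conjecture is true for convex inclusions in every anisotropic medium, and three eigenstresses suffice (Theorem \ref{thm-convex}).
\item[(ii)] The conjecture is true without convexity for all cubic and transversely isotropic media, and for almost every medium in each lower symmetry class (Theorem \ref{thm-main} and Corollary \ref{cor-classes}).
\end{itemize}
One case is left open, that of a nonconvex inclusion in a medium which violates Condition \ref{cond} below. For all media and all shapes we prove that the ellipsoid is characterized by its response to affine eigenstresses (Theorem \ref{thm-affine}).

Our plan has a parallel in the work of Ammari, Ruiz, Yu and Zhang \cite{ARYZ} on plasmonic resonances. They use the Helmholtz decomposition to put the Maxwell boundary operator in triangular form. The diagonal entries are scalar operators, which they study in the energy inner product of a single layer potential. They then expand to second order in the size of the particle. We likewise extract a scalar operator from a vector problem, use the definiteness of its energy, and vary the size. The Helmholtz decomposition does not split a general anisotropic system, so an algebraic argument replaces it. No theorem of \cite{ARYZ} is needed.

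We also use the representation of an anisotropic interaction energy as an average over one-dimensional projections, as in Carrillo and Shu \cite{CS}. That paper and \cite{MMRSV} show that the minimizers of such energies with quadratic confinement are ellipsoids. A minimizer satisfies an inequality outside its support. In Eshelby's problem nothing is known outside the inclusion, and our arguments use only interior information.

In section \ref{sec-prelim} we collect notation and three classical facts. In section \ref{sec-form} we express the uniformity property through Fourier multipliers. Section \ref{sec-convex} treats convex inclusions by means of a sharp one-dimensional inequality. In section \ref{sec-scalar} we reduce the elastic system to a scalar potential of order two or four. In section \ref{sec-general} we show that a potential of order four determines the ellipsoid, and deduce the second main result. Section \ref{sec-explicit} verifies the algebraic condition for the symmetry classes, and section \ref{sec-affine} deals with affine eigenstresses.

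\section{Preliminaries}\label{sec-prelim}

Throughout, $D\subset\R^3$ is a bounded, simply connected Lipschitz domain with connected complement, and the origin is its center of mass. We use the following notation.
\begin{itemize}
\item $\chi$ is the characteristic function of $D$, and $\hat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$.
\item A \emph{symbol of degree $k$} is a smooth function on $\R^3\setminus\{0\}$ which is positively homogeneous of degree $k$. If $m$ is a symbol of degree $k>-3$ and $f\in L^2$ has compact support, $\Op(m)[f]$ is the inverse Fourier transform of $m\hat f$.
\item A \emph{form} is a homogeneous polynomial.
\item The ellipsoid of inertia $E$ of $D$, its support function $h$, and the operator $\Delta_A$ are given by
\[
A=\frac{5}{|D|}\int_D xx^T\,dx,\quad E=\{x\cdot A^{-1}x<1\},\quad h(\xi)=\sqrt{\xi\cdot A\xi},\quad \Delta_A=\sum_{i,j}A_{ij}\p_i\p_j.
\]
\end{itemize}
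By the definition of $A$, every quadratic form $p$ satisfies
\begin{equation}\label{eq-moment}
\int_D p\,dx=\frac{|D|}{10}\,\Delta_A p.
\end{equation}

We shall use the following known results.
\begin{lem}\label{lem-known}
\begin{enumerate}
\item[(i)] If $\int_D|x-y|^{-1}dy$ is a quadratic polynomial of $x\in D$, then $D$ is an ellipsoid \cite{Dive,Nik,KM}.
\item[(ii)] A convex body in $\R^n$ with center of mass $0$ and identity covariance matrix lies in the closed ball of radius $\sqrt{n(n+2)}$ about $0$ \cite[Theorem 4.1]{KLS}. In particular, if $D$ is convex, then $D\subset\sqrt3\,E$.
\item[(iii)] If $\eta\in H^1(-b,b)$ is real and orthogonal to $1,s,s^2$, then
\[
\int_{-b}^b(b^2-s^2)\,\eta'^2\,ds\ge12\int_{-b}^b\eta^2\,ds.
\]
\end{enumerate}
\end{lem}
Part (iii) holds because the Legendre polynomial of degree $n$ has eigenvalue $n(n+1)$. Our choice of origin has the following consequence.

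\begin{lem}\label{lem-odd}
Let $m$ be an odd symbol of degree $-1$. If $\Op(m)[\chi]$ agrees in $D$ with an affine function, then this affine function vanishes at $0$.
\end{lem}
\begin{proof}
Its value at $0$ is its mean over $D$, which equals $(2\pi)^{-3}|D|^{-1}\int m|\hat\chi|^2d\xi$. The integral converges absolutely and the integrand is odd.
\end{proof}

\section{Potential formulation for the inclusion problem}\label{sec-form}

The medium is described by a constant real tensor $C$ with $C_{ijkl}=C_{jikl}=C_{klij}$, positive definite on symmetric matrices. Its acoustic tensor and the determinant of the latter are
\[
L(\xi)_{ik}=\sum_{j,l}C_{ijkl}\,\xi_j\xi_l,\qquad P(\xi)=\det L(\xi).
\]
For real $\xi\ne0$ the matrix $L(\xi)$ is symmetric and positive definite. Thus $P$ is a positive form of degree six.

An eigenstress is a symmetric matrix $\sigma$. It creates the displacement $u$, unique up to a constant, which solves
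\begin{equation}\label{eq-problem}
\nabla\cdot(C\nabla u)=\nabla\cdot(\sigma\chi)\quad\text{in }\R^3,\qquad\nabla u\in L^2(\R^3).
\end{equation}
The strain is $\varepsilon=\frac12(\nabla u+\nabla u^T)$. Taking Fourier transforms gives
\begin{equation}\label{eq-grad}
\p_ku=\Op\big(\xi_kL(\xi)^{-1}\sigma\xi\big)[\chi].
\end{equation}

\begin{definition}
We say that $D$ has the Eshelby property if $\varepsilon$ is constant in $D$ for every constant symmetric matrix $\sigma$.
\end{definition}

Let $e_1,e_2,e_3$ be an orthonormal basis, and set $\sigma^{ij}=e_ie_j^T+e_je_i^T$. We have the identities
\begin{align}
\p_j\p_ku_i&=\p_j\varepsilon_{ik}+\p_k\varepsilon_{ij}-\p_i\varepsilon_{jk},\label{eq-strain}\\
2\xi_j\xi_k\,e_i&=\xi_j\,\sigma^{ik}\xi+\xi_k\,\sigma^{ij}\xi-\xi_i\,\sigma^{jk}\xi.\label{eq-span}
\end{align}

\begin{lem}\label{lem-form}
\begin{enumerate}
\item[(i)] If $D$ has the Eshelby property, then $\Op(\xi^\alpha(L^{-1})_{ij})[\chi]=0$ in $D$ for all $i,j$ and $|\alpha|=3$.
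\item[(ii)] If $\varepsilon$ is constant in $D$ for $\sigma=\sigma^{11},\sigma^{12},\sigma^{13}$, then $\Op((L^{-1})_{11})[\chi]$ is a polynomial of degree at most two in $D$.
\end{enumerate}
\end{lem}
\begin{proof}
If the strain created by $\sigma$ is constant in $D$, then \eqref{eq-grad} and \eqref{eq-strain} give $\Op(\xi_j\xi_kL^{-1}\sigma\xi)[\chi]=0$ in $D$ for all $j,k$. Part (i) now follows from \eqref{eq-span}. Part (ii) follows from
\[
\xi_l(L^{-1})_{11}=(L^{-1}\sigma^{1l}\xi)_1-\tfrac12(L^{-1}\sigma^{11}\xi)_l,
\]
which holds because $L^{-1}$ is symmetric.
\end{proof}

\begin{rmk}
Suppose that $D$ is filled with a second material $C'$, with $C-C'$ invertible on symmetric matrices, and that every uniform remote strain $\varepsilon^0$ creates a uniform strain $\varepsilon^1$ in $D$. The perturbation of the displacement then solves \eqref{eq-problem} with $\sigma=(C-C')\varepsilon^1$. If $\varepsilon^1=0$, there is no perturbation, so $\varepsilon^0=0$. Hence $\varepsilon^0\mapsto\sigma$ is bijective and $D$ has the Eshelby property. Our results therefore apply to inhomogeneities as well.
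\end{rmk}

\section{Convex inclusions}\label{sec-convex}

We begin with an inequality in one variable.

\begin{lem}\label{lem-1d}
Let $a>0$, and let $G\ge0$ be a nonzero Lipschitz function on $\R$, supported in $[-\sqrt3a,\sqrt3a]$, such that
\[
\int sG\,ds=0,\qquad\int s^2G\,ds=\frac{a^2}{7}\int G\,ds.
\]
Then
\[
Q_a(G):=\int\big[(7a^2-s^2)\,G'^2-20\,G^2\big]ds\ge0,
\]
and equality implies that $G$ is a multiple of $(a^2-s^2)_+^2$.
\end{lem}
\begin{proof}
Let $G_0=(1-s^2)_+^2$, so that $\int s^2G_0=\frac17\int G_0$. By scaling we may assume that $a=1$ and $\int G=\int G_0$. Then $\eta=G-G_0$ is orthogonal to $1,s,s^2$. We have $G_0'(\pm1)=0$ and
\[
-\big((7-s^2)G_0'\big)'-20\,G_0=8(1-7s^2)\qquad\text{for }|s|<1.
\]
Integration by parts gives $Q_1(G_0)=8\int(1-7s^2)G_0=0$ and
\[
Q_1(G)=Q_1(\eta)+16\int_{|s|<1}(1-7s^2)\,\eta\,ds=Q_1(\eta)+16\int_{|s|>1}(7s^2-1)\,G\,ds\ge Q_1(\eta).
\]
In the second equality we used $\int(1-7s^2)\eta=0$. Since $7-s^2\ge\frac73(3-s^2)$, Lemma \ref{lem-known}(iii) with $b=\sqrt3$ yields $Q_1(\eta)\ge(28-20)\int\eta^2$.
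\end{proof}

Let $D$ be convex, with gauge $\|x\|_D=\inf\{t>0:x\in tD\}$. We superpose the copies of $D$ of all smaller sizes and define the Lipschitz function
\begin{equation}\label{eq-rho}
\rho(x)=\int_0^12t\,\chi(x/t)\,dt=\big(1-\|x\|_D^2\big)_+.
\end{equation}

\begin{lem}\label{lem-identity}
Let $D$ be convex and let $R$ be a real even symbol of degree $-2$. If $w=\Op(R)[\chi]$ is a polynomial of degree at most two in $D$, then
\begin{equation}\label{eq-identity}
7\int_{\R^3}h^2R\,|\hat\rho|^2\,d\xi=4\int_{\R^3}R\,|\hat\chi|^2\,d\xi.
\end{equation}
\end{lem}
\begin{proof}
By Lemma \ref{lem-odd}, applied to $\nabla w$, we have $w=w_0+w_2$ in $D$, where $w_0$ is a constant and $w_2$ is a quadratic form. Set $\gamma=-\Delta_Aw_2$.

We can write $w=W*\chi$, where $W$ is even, smooth away from $0$ and homogeneous of degree $-1$. Exchanging $x$ and $y$ and using Euler's identity, we find
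\[
\int_Dx\cdot\nabla w\,dx=\frac12\int_D\int_D(x-y)\cdot\nabla W(x-y)\,dx\,dy=-\frac12\int_Dw\,dx.
\]
Together with \eqref{eq-moment}, this gives
\begin{equation}\label{eq-first}
(2\pi)^{-3}\int R|\hat\chi|^2d\xi=\int_Dw\,dx=-4\int_Dw_2\,dx=\frac25\gamma|D|.
\end{equation}

The operator $\Op(h^2R)$ is bounded and self-adjoint on $L^2$, and it commutes with dilations. Moreover, $\Op(h^2R)[\chi]=-\Delta_Aw=\gamma$ in $D$. Hence $\Op(h^2R)[\chi(\cdot/t)]=\gamma$ in $tD$. The sets $tD$ are nested, so
\[
\big(\Op(h^2R)[\chi(\cdot/t)],\,\chi(\cdot/s)\big)_{L^2}=\gamma|D|\min(s,t)^3.
\]
By \eqref{eq-rho},
\[
(2\pi)^{-3}\int h^2R|\hat\rho|^2d\xi=\gamma|D|\int_0^1\!\int_0^14st\min(s,t)^3\,ds\,dt=\frac8{35}\gamma|D|.
\]
Comparison with \eqref{eq-first} proves \eqref{eq-identity}.
\end{proof}

\begin{prop}\label{prop-convex}
Under the assumptions of Lemma \ref{lem-identity}, if $R>0$, then $D=E$.
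\end{prop}
\begin{proof}
For a unit vector $\theta$, let $G_\theta(s)$ be the integral of $\rho$ over the plane $x\cdot\theta=s$. This is a nonnegative Lipschitz function, and $\hat G_\theta(r)=\hat\rho(r\theta)$. Its support is $\{x\cdot\theta:x\in\overline D\}$, which lies in $[-\sqrt3h(\theta),\sqrt3h(\theta)]$ by Lemma \ref{lem-known}(ii). For a form $p$ of degree $k$, \eqref{eq-rho} gives $\int p\rho=\frac2{k+5}\int_Dp$. Thus
\[
\int G_\theta=\frac25|D|,\qquad\int sG_\theta=0,\qquad\int s^2G_\theta=\frac2{35}|D|\,h(\theta)^2,
\]
and Lemma \ref{lem-1d} applies with $a=h(\theta)$.

We have $2\chi=2\rho-x\cdot\nabla\rho$ almost everywhere, that is, $2\hat\chi=(5+\xi\cdot\nabla)\hat\rho$. Therefore $r\mapsto2\hat\chi(r\theta)$ is the Fourier transform of $4G_\theta-sG_\theta'$. An integration by parts shows that
\[
\int(4G_\theta-sG_\theta')^2\,ds=\int\big(s^2G_\theta'^2+20\,G_\theta^2\big)ds.
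\]
In polar coordinates, Plancherel's theorem on each line through $0$ turns \eqref{eq-identity} into
\[
\int_{S^2}R(\theta)\,Q_{h(\theta)}(G_\theta)\,d\theta=0.
\]
So equality holds in Lemma \ref{lem-1d} for almost every $\theta$, and for these $\theta$ the support of $G_\theta$ is $[-h(\theta),h(\theta)]$. By continuity, the convex sets $D$ and $E$ have the same support function.
\end{proof}

We can now state the first main result.

\begin{thm}\label{thm-convex}
Let $C$ be any positive definite elasticity tensor and let $D$ be convex. If the strain is constant in $D$ for each of the eigenstresses $\sigma^{11},\sigma^{12},\sigma^{13}$, then $D$ is an ellipsoid. In particular, a convex inclusion with the Eshelby property is an ellipsoid.
\end{thm}
\begin{proof}
Apply Lemma \ref{lem-form}(ii) and Proposition \ref{prop-convex} with $R=(L^{-1})_{11}>0$.
\end{proof}

\section{Reduction to a scalar potential}\label{sec-scalar}

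For a general inclusion the sets $tD$ are not nested, and we shall vary the size only infinitesimally. This requires a more regular scalar potential, or else the Newtonian one. In this section we extract such a potential from $L^{-1}=(\adj L)/P$.

Let $I\subset\C[\xi_1,\xi_2,\xi_3]$ be the ideal generated by the entries of the adjugate $\adj L$. These are forms of degree four, and $P\in I$. By Lemma \ref{lem-form}(i), the Eshelby property implies that
\begin{equation}\label{eq-ideal}
\Op(p/P)[\chi]=0\ \text{ in }D\qquad\text{for every form }p\in I\text{ of degree }7.
\end{equation}
Let $\cO$ be the structure sheaf of the complex projective plane $\PP$, and let $\mathcal I\subset\cO$ be the ideal sheaf of $I$. Its zero set is
\[
Z=\{\zeta\in\PP:\operatorname{rank}L(\zeta)\le1\}.
\]
We say that a form \emph{vanishes on $Z$} if it belongs locally to $\mathcal I$ at every point, so that multiplicities are taken into account. If $Z$ is empty, every form vanishes on $Z$. If $Z$ is finite, we put $\mu=\sum_{\zeta\in Z}\dim\cO_\zeta/\mathcal I_\zeta$.

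The next lemma uses the cohomology of line bundles on $\PP$ \cite[Section III.5]{Har}, and the familiar device of a complex which is exact outside a small set, as in \cite{GLP}.

\begin{lem}\label{lem-sat}
If $Z$ is finite or empty, every form of degree $7$ which vanishes on $Z$ belongs to $I$.
\end{lem}
\begin{proof}
Let $\cF$ be the sheaf of $3\times3$ matrices modulo those of the form $LB$. It is defined by the exact sequence
\[
0\longrightarrow\cO(-2)^9\xrightarrow{\ B\mapsto LB\ }\cO^9\longrightarrow\cF\longrightarrow0.
\]
Since $H^1(\cO(1))=H^2(\cO(-1))=0$, every global section of $\cF(3)$ is represented by a matrix of cubic forms, and $H^1(\cF(1))=0$. Let $\mathcal J$ be the image of $\mathcal I$ in $\cO/(P)$. Consider
\[
\cF(1)\xrightarrow{\ \varphi\ }\cF(3)\xrightarrow{\ \psi\ }\mathcal J(7),\qquad\varphi(B)=BL,\quad\psi(B)=\tr\big((\adj L)B\big).
\]
Both products of $L$ and $\adj L$ equal $P$ times the identity. Hence $\psi$ is well defined and $\psi\varphi=0$. By the definition of $\mathcal J$, the map of sheaves $\psi$ is onto.

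We claim that $\ker\psi=\im\varphi$ outside $Z$. Near a point where $L$ has rank at least two, we can write $L=U\Lambda V$, with $U,V$ invertible and $\Lambda=\operatorname{diag}(1,1,P)$. If $B=UB'V$, then $\psi(B)$ is a unit times $B'_{33}$ modulo $P$. Thus $\psi(B)=0$ exactly when $B'=\Lambda B_1+B_2\Lambda$ for some $B_1,B_2$. This means that the class of $B$ lies in $\im\varphi$, and proves the claim.

The sheaf $\ker\psi/\im\varphi$ therefore has finite support, so its $H^1$ vanishes. The sheaf $\ker\varphi$ is supported on the curve $P=0$, so its $H^2$ vanishes. Consequently $H^1(\im\varphi)$ is a quotient of $H^1(\cF(1))=0$. It follows that $H^1(\ker\psi)=0$, and $\psi$ is onto on global sections.

A form of degree $7$ vanishing on $Z$ defines a global section of $\mathcal J(7)$. It is therefore equal to $\tr((\adj L)B)+P\ell$, with $B$ a matrix of cubic forms and $\ell$ a linear form.
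\end{proof}

In an isotropic medium $L(\xi)\xi$ is a constant multiple of $|\xi|^2\xi$. This is why the Helmholtz decomposition splits off a scalar equation. The following lemma finds vectors that play the same role for any quadratic factor of $P$.

\begin{lem}\label{lem-red}
If $Z$ is infinite, then $P$ is reducible over $\C$. If $P$ is reducible over $\C$, there is a factorization $P=qr$, with $q$ a positive definite real quadratic form, such that $rp\in I$ for every cubic form $p$.
\end{lem}
\begin{proof}
A complex form of odd degree has a zero on $S^2$, by the Borsuk--Ulam theorem. Hence all factors of $P$ have even degree. If $P$ is reducible, it has one or three quadratic factors, counted with multiplicity. Complex conjugation permutes them, so one of them is real up to a constant. It has no real zero, so we may take it positive definite.

For any such factorization $P=qr$, multiplication by $\adj L$ shows that
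\begin{equation}\label{eq-kernel}
La=q\,a'\quad\Longrightarrow\quad ra=(\adj L)\,a'.
\end{equation}

Suppose first that $Z$ is finite or empty and that $P$ is reducible. By Lemma \ref{lem-sat}, it suffices to show that $r$ vanishes on $Z$. Where $q\ne0$ this follows from $r=P/q$. At a point $\zeta$ of the smooth conic $q=0$, the ring $\cO_\zeta/(q)$ is a discrete valuation ring, over which $L$ is singular. So there is $a\in\cO_\zeta^3$ with $a(\zeta)\ne0$ and $La\equiv0$ modulo $q$. One component of $a$ is a unit, and \eqref{eq-kernel} gives $r\in\mathcal I_\zeta$.

Suppose now that $Z$ is infinite. The entries of $\adj L$ then have a common irreducible factor $q$. Since $\det\adj L=P^2$, the form $q^3$ divides $P^2$, and so $q^2$ divides $P$. Thus $P$ is reducible and $q$ is quadratic. As $\bar q^{\,2}$ also divides $P$, we may again take $q$ real and positive definite.

Parametrize the conic $q=0$ by $\xi=\kappa(t)$, where the components of $\kappa$ form a basis of the quadratic forms in $t=(t_1,t_2)$. Composition with $\kappa$ maps the forms of degree $k$ in $\xi$ onto those of degree $2k$ in $t$, and its kernel consists of the multiples of $q$. The symmetric matrix $L\circ\kappa$ has rank at most one and entries of degree four. Hence $L\circ\kappa=\lambda bb^T$, where $\lambda$ is a form and the components of $b$ are forms of a common degree $j\le2$ with no common zero. (If $L\circ\kappa=0$, take $b=e_1$.)

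Given a form $m(t)$ of degree $6-j$ and an index $k$, choose a vector $a$ of cubic forms with $a\circ\kappa=m\,e_k\times b$. Then $La\equiv0$ modulo $q$, so the components of $ra$ belong to $I$ by \eqref{eq-kernel}. Up to sign, every product $mb_i$ occurs as a component of some such $a\circ\kappa$. These products span the forms of degree six in $t$. This is clear if $j=0$. Otherwise two linear combinations of the $b_i$ are coprime, and two coprime binary forms of degree $j$ generate all forms of degree at least $2j-1$. Thus every cubic form is a combination of components of such vectors $a$ and a multiple of $q$. Since $rq=P\in I$, the lemma follows.
\end{proof}

We introduce the following condition on the medium.

\begin{cond}\label{cond}
Either $P$ is reducible over $\C$, or some real quadratic form $c\ge0$, $c\not\equiv0$, vanishes on $Z$.
\end{cond}

\begin{lem}\label{lem-mu}
Condition \ref{cond} holds if $Z$ is empty. More generally, it can fail only if $P$ is irreducible, $Z$ is finite and $\mu\ge6$.
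\end{lem}
\begin{proof}
If $Z$ is empty, take $c=|\xi|^2$. Let $P$ be irreducible, so that $Z$ is finite by Lemma \ref{lem-red}. The ideal $I$ is invariant under conjugation and $Z$ has no real point. Hence $Z$ consists of conjugate pairs and $\mu$ is even. Choose one point from each pair. If $\mu\le4$, membership in $\mathcal I$ at the chosen points imposes at most two linear conditions on a linear form. Let $\ell\ne0$ satisfy them. Then $c=\ell\bar\ell$ vanishes on $Z$, and $c=|\ell|^2$ on $\R^3$.
\end{proof}

\section{Inclusions of arbitrary shape}\label{sec-general}

Let $\cE=x\cdot\nabla$ be the generator of dilations, and define
\[
\cT=\cE(\cE+3)-\Delta_A.
\]
Thus $\cT\chi$ combines second variations of the inclusion with respect to its size and its position. Since $\cE^*=-\cE-3$, the operator $\cT$ is formally self-adjoint.

\begin{lem}\label{lem-T}
\begin{enumerate}
\item[(i)] $\int_D\cT p\,dx=0$ for every polynomial $p$ of degree at most two.
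\item[(ii)] If $\cT\chi=0$, then $D=E$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $\cT1=0$, $\cT x_j=4x_j$, and $\cT p=10p-\Delta_Ap$ for a quadratic form $p$. Hence (i) follows from the choice of origin and \eqref{eq-moment}.

On the Fourier side, $\cT$ becomes $\cE_\xi(\cE_\xi+3)+h^2$, where $\cE_\xi=\xi\cdot\nabla_\xi$. Expand the entire function $\hat\chi$ in forms $\phi_k$ of degree $k$. The equation $\cT\chi=0$ reads
\[
\phi_1=0,\qquad k(k+3)\,\phi_k=-h^2\phi_{k-2}\quad(k\ge2).
\]
So $\hat\chi$ is determined by $\phi_0=|D|$. The Fourier transform of the characteristic function $\chi_E$ of $E$ is $3|E|(\sin h-h\cos h)/h^3$, which satisfies the same recursion. Therefore $\chi=(|D|/|E|)\chi_E$ almost everywhere, and $D=E$.
\end{proof}

\begin{prop}\label{prop-four}
Let $R\ge0$, $R\not\equiv0$, be an even symbol of degree $-4$. If $\Op(\xi^\alpha R)[\chi]=0$ in $D$ for all $|\alpha|=5$, then $D=E$.
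\end{prop}
\begin{proof}
The absolutely convergent integral
\[
K(x)=(2\pi)^{-3}\int_{\R^3}R(\xi)\big(\cos(x\cdot\xi)-1\big)d\xi
\]
defines a continuous function, homogeneous of degree one. For $f\in C_c^\infty$, Fubini's theorem and the evenness of $R$ give
\begin{equation}\label{eq-K}
\p^\alpha(K*f)=\Op\big((i\xi)^\alpha R\big)[f],\qquad|\alpha|\ge2.
\end{equation}
The multiplier is bounded when $|\alpha|=4$. Hence, for every ball $B$, the map $f\mapsto K*f$ is continuous from $L^2(B)$ to $H^4_{\rm loc}(\R^3)$, and \eqref{eq-K} extends to $f=\chi$.

By hypothesis, $v=K*\chi$ agrees in $D$ with a polynomial $v_0+\dots+v_4$, where $v_k$ is a form of degree $k$. Lemma \ref{lem-odd}, applied to the third derivatives of $v$, shows that $v_3=0$.

The homogeneity of $K$ implies $K*(\cE f)=(\cE-4)(K*f)$. Therefore
\[
K*(\cT f)=\cT'(K*f),\qquad\cT'=(\cE-4)(\cE-1)-\Delta_A.
\]
The factor $\cE-4$ annihilates $v_4$, and $v_3=0$. It follows that $\cT'v$ is a polynomial of degree at most two in $D$.

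Let $f\in C_c^\infty$ be real. Since $\cT f$ has integral zero, the definition of $K$ gives
\[
(2\pi)^{-3}\int R\,|\widehat{\cT f}|^2\,d\xi=\int(\cT f)\,\big(K*\cT f\big)\,dx=\int f\;\cT\cT'(K*f)\,dx.
\]
We let $f$ run through mollifications of $\chi$. The right-hand side converges, because $\cT\cT'$ has order four and smooth coefficients. On the left, $\widehat{\cT f}\to\widehat{\cT\chi}$ pointwise. By Fatou's lemma and Lemma \ref{lem-T}(i),
\[
(2\pi)^{-3}\int R\,|\widehat{\cT\chi}|^2\,d\xi\le\int_D\cT(\cT'v)\,dx=0.
\]
The real analytic function $\widehat{\cT\chi}$ thus vanishes on the nonempty open set $\{R>0\}$. Hence $\cT\chi=0$, and Lemma \ref{lem-T}(ii) applies.
\end{proof}

We have arrived at the second main result.

\begin{thm}\label{thm-main}
Assume Condition \ref{cond}. If $D$ has the Eshelby property, then $D$ is an ellipsoid.
\end{thm}
\begin{proof}
Suppose that $P$ is reducible, and write $P=qr$ as in Lemma \ref{lem-red}. Taking $p=\xi^\alpha r$ with $|\alpha|=3$ in \eqref{eq-ideal}, we see that $\Op(1/q)[\chi]$ is a quadratic polynomial in $D$. A linear change of variables turns this function into a multiple of the Newtonian potential of the image of $D$. By Lemma \ref{lem-known}(i), $D$ is an ellipsoid.

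Suppose that $P$ is irreducible. Then $Z$ is finite or empty by Lemma \ref{lem-red}. Let $c$ be given by Condition \ref{cond}. By Lemma \ref{lem-sat}, $\xi^\alpha c\in I$ for $|\alpha|=5$. In view of \eqref{eq-ideal}, Proposition \ref{prop-four} applies with $R=c/P$.
\end{proof}

\begin{rmk}
In the irreducible case, the proof uses neither the regularity of $\p D$ nor the topological assumptions beyond connectedness. It shows that any bounded connected open set with the Eshelby property is an ellipsoid up to a null set.
\end{rmk}

\section{Explicit computations for the symmetry classes}\label{sec-explicit}

We use the Voigt notation $c_{ij}$ for the elastic constants.

\begin{lem}\label{lem-cubic}
Let $C$ be cubic, and set $a=c_{11}-c_{12}-2c_{44}$ and $b=c_{12}+c_{44}$. If $ab=0$, then $P$ is reducible. If $ab\ne0$, then $Z$ is empty.
\end{lem}
\begin{proof}
In the axes of the crystal,
\[
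L(\xi)=\operatorname{diag}(d_1,d_2,d_3)+b\,\xi\xi^T,\qquad d_i=c_{44}(\xi_1^2+\xi_2^2+\xi_3^2)+a\,\xi_i^2.
\]
If $b=0$, then $P=d_1d_2d_3$. If $a=0$, then $P$ is a multiple of $|\xi|^6$.

Let $ab\ne0$, and suppose that $\zeta\in Z$. If no coordinate of $\zeta$ vanishes, the identity
\[
L_{11}L_{23}-L_{12}L_{13}=b\,\zeta_2\zeta_3\,d_1
\]
and its permutations give $d_1=d_2=d_3=0$. Hence $\zeta_1^2=\zeta_2^2=\zeta_3^2$, and $\zeta$ is a real point of $\PP$. This is impossible. If two coordinates vanish, $\zeta$ is again real.

We may therefore assume that $\zeta_3=0$ and $\zeta_1\zeta_2\ne0$. Then $L(\zeta)$ is block diagonal and $L_{12}\ne0$, so $L_{33}=c_{44}(\zeta_1^2+\zeta_2^2)=0$. Thus $\zeta=(1,\pm i,0)$. At these points
\[
L_{11}L_{22}-L_{12}^2=b^2-(a+b)^2=-a\,(c_{11}+c_{12}).
\]
This is nonzero, because positive definiteness implies $c_{11}>|c_{12}|$. We have reached a contradiction.
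\end{proof}

\begin{cor}\label{cor-classes}
An inclusion with the Eshelby property is an ellipsoid
\begin{enumerate}
\item[(i)] in every cubic medium and in every transversely isotropic medium;
\item[(ii)] in every triclinic, monoclinic, orthotropic, tetragonal or trigonal medium whose tensor lies outside a proper algebraic subset of the linear space of tensors with that symmetry.
\end{enumerate}
\end{cor}
\begin{proof}
We verify Condition \ref{cond}. For cubic media it follows from Lemmas \ref{lem-cubic} and \ref{lem-mu}. For a transversely isotropic medium with axis $e_3$, the vector $\xi\times e_3$ is an eigenvector of $L(\xi)$ with eigenvalue $c_{66}(\xi_1^2+\xi_2^2)+c_{44}\xi_3^2$. This quadratic form therefore divides $P$.

Let $V$ be the space of tensors invariant under one of the five groups in (ii), and let $V_\C$ be its complexification. The pairs $(C,\zeta)$ with $\adj L(\zeta)=0$ form an algebraic subset of $V_\C\times\PP$. By elimination theory, its projection to $V_\C$ is algebraic. Each of the five groups is contained in the symmetry group of a cube. So $V$ contains positive definite cubic tensors with $ab\ne0$, and by Lemma \ref{lem-cubic} these lie outside the projection. Hence $Z$ is empty outside a proper algebraic subset of $V$, and Lemma \ref{lem-mu} applies.
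\end{proof}

\begin{rmk}
The exceptional set in (ii) is closed and has measure zero. We do not claim that Condition \ref{cond} holds for every tensor. For a tensor that violates it, Theorem \ref{thm-convex} shows that a counterexample to the conjecture would have to be nonconvex, but we have not excluded one.
\end{rmk}

\section{Affine eigenstresses}\label{sec-affine}

Problem \eqref{eq-problem} also makes sense when $\sigma$ depends on $x$. In an ellipsoid, an affine eigenstress creates an affine strain \cite{AB}. The converse requires neither convexity nor Condition \ref{cond}.

\begin{thm}\label{thm-affine}
Let $C$ be any positive definite elasticity tensor. If the strain is affine in $D$ for every affine symmetric eigenstress $\sigma(x)$, then $D$ is an ellipsoid.
\end{thm}
\begin{proof}
Let $R=\tr L^{-1}>0$. For the eigenstress $x_l\sigma^{ij}$, formula \eqref{eq-grad} holds with $\sigma=\sigma^{ij}$ and with $x_l\chi$ in place of $\chi$. By \eqref{eq-strain}, the third derivatives of $u$ vanish in $D$. By \eqref{eq-span}, we obtain
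\[
\Op(\xi^\alpha R)[x_l\chi]=0\ \text{ in }D,\qquad|\alpha|=4.
\]
Let $B$ be a real antisymmetric matrix and let $X(x)=ABx$. Then $w=\sum_j\p_j\Op(R)[X_j\chi]$ is a polynomial of degree at most two in $D$. Write its quadratic part as $x\cdot Hx$, with $H$ symmetric. Since $\int_DX=0$, Plancherel's theorem gives
\[
(2\pi)^{-3}\int R\,\big|\xi\cdot\widehat{X\chi}\big|^2d\xi=-\int_DX\cdot\nabla w\,dx=-\frac{2|D|}5\tr(HABA)=0,
\]
because $ABA$ is antisymmetric. Hence $\nabla\cdot(X\chi)=0$. As $\nabla\cdot X=\tr(AB)=0$, the set $D$ is invariant under $e^{tAB}$ for all $t$.

It follows that $A^{-1/2}D$ is invariant under $\exp(A^{1/2}BA^{1/2})$ for every antisymmetric $B$, that is, under all rotations. Since it is connected and has connected complement, it is a ball.
\end{proof}

\end{document}
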